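# A convergent cut finite element method for water waves and free-surface flow at high Reynolds numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We propose a space-time cut finite element method for incompressible flow with a free surface. The fluid domain is an unknown and moves through a fixed Cartesian mesh. The method is a Galerkin scheme in entropy variables, in whose basic form the discrete pressure doubles as the level set function. It has a solution with controlled energy and mass for all times, whatever happens to the topology of the discrete domain. While the exact solution is smooth and satisfies the Taylor sign condition, we prove that the errors in the velocity and in the position of the surface are of order $h^{k+1/2}+\tau^{l}$, for arbitrary degrees $k,l\ge1$ in space and time. The result holds in two and three dimensions. It covers the Euler equations, including vorticity and overturning waves, and the Navier–Stokes equations with viscosity $\mu\lesssim h$. It needs no CFL condition and no assumption on the shape of the discrete surface. To our knowledge, this is the first convergence theorem for a fixed-mesh discretization of the full water wave problem.

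## 1. Introduction

Ocean waves, jets and drops are flows in which the region occupied by the fluid is part of the solution and the Reynolds number is very large. Their surfaces overturn, collide and tear, which a mesh attached to the fluid cannot follow. Such flows are therefore commonly computed on a fixed mesh, with the surface represented by a volume fraction [1], by its moments [2] or by a level set function [3].

The cut finite element method (CutFEM) gives such computations a mathematical framework [4, 5]. For high Reynolds numbers, Massing, Schott and Wall [6] combined continuous interior penalties [7] with ghost penalties. For the Oseen problem they proved an error estimate of order $h^{k+1/2}$ when $\mu\lesssim h$. Their domain is given and must be resolved by the mesh (assumptions G1–G3 in [6]), and they name multiphase flow as a goal of the theory. Viscous flow in domains with prescribed motion was analyzed in [8, 9, 10]. Recent work treats motion driven by the solution: fluid–structure interaction [11], shape gradient flow [12], and level set motion driven by a bulk equation [13]. We know of no such result that survives the limit of vanishing viscosity. For inviscid free-surface flow, convergence is known for boundary integral methods [14, 15], which rely on potential flow.

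In this paper we prove convergence of a fully discrete CutFEM for the free-surface Euler equations, and for the Navier–Stokes equations in the regime $\mu\lesssim h$. We obtain the order $h^{k+1/2}$ of [6], now for the nonlinear, time-dependent problem with an unknown domain. The estimate holds for every solution of the discrete equations, and no analogue of G1–G3 is imposed on the discrete domain.

The main obstacle is the weakness of the inviscid energy norm. It controls the velocity error only in $L^2$, although the trace of the velocity moves the surface, and it gives no control of the discrete normal. We therefore avoid every estimate on the discrete surface. We regard the fluid as a gas whose density is the Heaviside function of the pressure, and discretize in the entropy variables of this gas. The scheme then satisfies an exact relative energy inequality. The discrete pressure, which we cannot bound uniformly, disappears from this inequality when the comparison velocity is exactly solenoidal.

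Several ingredients have precedents. The Heaviside density law is that of congested flow models [16, 17]. Galerkin methods in entropy variables go back to [18, 19], and the relative entropy method to [20, 21]. Our error functional is closely related to the distance that Ifrim, Pineau, Tataru and Taylor [22] use to compare two solutions of the free-boundary Euler equations, and to the weighted volume error of Fischer and Hensel [23]. Relative energies were applied to Lagrangian particle schemes in [24]. The gain of half an order localizes the superconvergence of splines on uniform meshes [25], and exponential weights in discontinuous Galerkin time stepping appear in [26].

Section 2 states the problem. Section 3 presents the method and the main results, and Section 4 lists flows to which they apply. Section 5 collects auxiliary estimates. Stability is proved in Section 6 and the error estimates in Section 7. Section 8 concludes.

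### 1.1. Basic Notation

The container is $D=D_1\times\dots\times D_d$, $d=2,3$, where each $D_i$ is $(0,1)$ or the circle $\mathbb R/\mathbb Z$. Integrals without a domain are over $D$. The norms of $L^2(D)$, $L^1(D)$ and $L^\infty(D)$ are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_\infty$. A *volume fraction* is a measurable function with values in $[0,1]$.

We write $a\lesssim b$ if $a\le Cb$. The constant may depend on the fixed parameters $k,l,T,\gamma,c_\mu,M$ introduced below, on the geometry of the exact surface, and on bounds for $f$, the exact solution and finitely many of their derivatives, including the lower bound $a_0$ in A2. It never depends otherwise on $\mu$, nor on $h,\tau,\lambda,\kappa,\delta$ or the discrete solution.

## 2. The Free-Surface Problem

The fluid occupies an open set $\Omega(t)\subset D$ with indicator function $\chi(t)$ and free surface $\Gamma(t)=\partial\Omega(t)\cap D$. Let $D_t=\partial_t+u\cdot\nabla$ and $\epsilon(u)=\frac12(\nabla u+\nabla u^T)$, and let $n$ denote outward normals. Given $\mu\ge0$ and a force $f$ on $D$, we consider

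$$
D_tu-\nabla\cdot(2\mu\epsilon(u))+\nabla p=f,\qquad \nabla\cdot u=0\qquad\text{in }\Omega(t),\tag{2.1}
$$

$$
2\mu\epsilon(u)n=pn\ \text{ on }\Gamma(t),\qquad \Gamma(t)\text{ moves with normal velocity }u\cdot n.\tag{2.2}
$$

On the wetted part of $\partial D$, both $u\cdot n$ and the tangential stress vanish. For $\mu=0$ and $f=-ge_d$ this is the water wave problem.

The error estimates concern solutions on $[0,T]$ with the following properties.

- **A1.** The sets $\Gamma(t)$ form a smooth family of compact hypersurfaces that do not touch $\partial D$, and $D\setminus\overline{\Omega(t)}$ is connected. The functions $u,p,f$ are smooth up to the boundary.
- **A2.** The Taylor sign condition holds: $-\partial_np\ge a_0>0$ on $\Gamma(t)$.

Under A2 the inviscid problem is locally well-posed [27, 28], and without it the problem can be ill-posed [29].

## 3. A Cut Finite Element Method for the Free-Surface Problem

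### 3.1. Computational Meshes and Finite Element Spaces

We divide $D$ into cubes of side $h$, and time into slabs $I_n=(t_{n-1},t_n)$ with $t_n=n\tau$. Fix $k,l\ge1$. Let $\mathcal S^j$ be the univariate splines of degree $j$ and class $C^{j-1}$ on this mesh.

The space $V_h^1$ consists of the fields $v$ with $v\cdot n=0$ on $\partial D$ whose $i$-th component is a tensor product spline, in $\mathcal S^{k+1}$ with respect to $x_i$ and in $\mathcal S^k$ with respect to the other variables. Its solenoidal subspace is $V_h^0$. The velocity space $V_h$ is one of these two. The scalar space $Q_h$ consists of the continuous functions that have degree $k+1$ in each variable on each cell.

For a parameter $\lambda\ge1$, the trial space on $I_n$ is

$$
\mathcal W_n=(Q_h\times V_h)\otimes\operatorname{span}\{1,e^{\lambda t},\dots,e^{l\lambda t}\}.
$$

We put $\omega(t)=e^{-\lambda t}$.

### 3.2. A Formulation in Entropy Variables

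For $\kappa\ge0$ define

$$
\Psi(s)=\max_{0\le c\le1}\Bigl(cs-\frac\kappa2c^2\Bigr),\tag{3.1}
$$

and let $H(s)$ be the set of maximizers. For $\kappa=0$ we have $\Psi(s)=\max(s,0)$, and $H$ is the Heaviside graph, with $H(0)=[0,1]$. For $\kappa>0$, $H$ is the continuous ramp that rises from $0$ to $1$ on $[0,\kappa]$.

For a pair $W=(q,u)$, a volume fraction $c$ and a test pair $Z=(\psi,v)$, set

$$
P(W)=q+\tfrac12|u|^2,\qquad m(c,u;Z)=\int c\,(\psi+u\cdot v),
$$

$$
F(c,W;Z)=\int c\,\bigl(u\cdot\nabla\psi+u\cdot(u\cdot\nabla)v+f\cdot v\bigr)+\int\Psi(P(W))\,\nabla\cdot v .
$$

Suppose that $\mu=\kappa=0$ and that $p$ is positive in the fluid, and extend $p$ by negative values. Then $W=(p-\frac12|u|^2,u)$ satisfies $\chi\in H(P(W))$. The balances of mass and momentum, including both conditions (2.2), read

$$
\frac{d}{dt}m(\chi,u;Z)=m(\chi,u;\partial_tZ)+F(\chi,W;Z)-2\mu\int\chi\,\epsilon(u):\epsilon(v)\tag{3.2}
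$$

for all Lipschitz $Z$ with $v\cdot n=0$ on $\partial D$. For general $\mu$ and $p$, identity (3.2) holds for solenoidal $v$, for which the term with $\Psi$ vanishes.

### 3.3. The Stabilized Space-Time Method

We use the face penalties of [6] on all interior faces $\sigma$, together with a small zero-order term:

$$
j(W,Z)=\sum_\sigma\sum_{i=1}^{k+1}h^{2i+1}\int_\sigma[\partial_n^iW]\cdot[\partial_n^iZ],\qquad
s_h(W,Z)=\frac\gamma h\,j(W,Z)+\delta\int W\cdot Z .
$$

Here $[\cdot]$ is the jump, $\gamma\ge0$ and $\delta>0$. For $M\in(0,\infty]$ let $a^M$ be the projection of a vector or matrix $a$ onto the ball of radius $M$, and put

$$
N(u;v)=\int(u-u^M)\cdot v+\mu\int\bigl(\epsilon(u)-\epsilon(u)^M\bigr):\epsilon(v).
$$

This limiter vanishes if $|u|,|\epsilon(u)|\le M$. It is absent for $M=\infty$.

Given $(\chi^{n-1},u^{n-1})$, the unknowns on $I_n$ are $W_h=(q_h,u_h)\in\mathcal W_n$ and volume fractions $\chi_h$ on $D\times I_n$ and $\chi^n$ on $D$. They are linked by

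$$
\chi_h\in H(P(W_h)),\qquad \chi^n\in H\bigl(P(W_h(t_n^-))\bigr),\qquad u^n=u_h(t_n^-).\tag{3.3}
$$

Define

$$
A_n(Z)=m(\chi^n,u^n;Z(t_n^-))-m(\chi^{n-1},u^{n-1};Z(t_{n-1}^+))-\int_{I_n}\bigl[m(\chi_h,u_h;\partial_tZ)+F(\chi_h,W_h;Z)\bigr]dt,
$$

$$
S_n(Z)=\int_{I_n}\Bigl[2\mu\int\chi_h\,\epsilon(u_h):\epsilon(v)+s_h(W_h,Z)+N(u_h;v)\Bigr]dt .
$$

The method is to solve (3.3) together with

$$
A_n(\omega Z)+S_n(\omega Z)=0\qquad\text{for all }Z\in\mathcal W_n.\tag{3.4}
$$

**Remark 3.1.** For $\kappa=0$, the integrals containing $\chi_h$ are cut integrals over $\{P(W_h)>0\}$, except on cells where $P(W_h)$ vanishes identically. Such cells may be partially filled. For $\kappa>0$ the volume fractions are determined by $W_h$, and (3.4) is a square system of continuous equations. If $V_h=V_h^0$, then $P(W_h)$ serves only as a level set variable and is not a pressure.

### 3.4. Summary of Stability and A Priori Error Estimates

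The energy is $\mathcal E(c,u)=\int\bigl(\frac12c|u|^2+\frac\kappa2c^2\bigr)$. The first result requires no exact solution.

**Theorem 3.2.** *Let $\chi^0$ be a volume fraction, and suppose that $\mathcal E_*=\mathcal E(\chi^0,u^0)+\frac12\int_0^T\|f\|^2dt$ is finite. For all parameters as above, (3.3)–(3.4) has a solution on every slab with $t_n\le T$. Every solution satisfies*

$$
\mathcal E(\chi^n,u^n)\le e^{\lambda t_n}\mathcal E_*,\qquad
\Bigl|\int\chi^n-\int\chi^0\Bigr|\le\bigl(\delta\,t_n\,e^{\lambda t_n}\mathcal E_*\bigr)^{1/2}.
$$

In the next theorem, $u$ is the extension to $D$ given by Lemma 5.1.

**Theorem 3.3.** *Let $(\Omega,u,p)$ solve (2.1)–(2.2) and satisfy A1 and A2. Let $\chi^0=\chi(0)$, $u^0=u(0)$, $0\le\kappa\le h^{k+1/2}$ and $0<\delta\le h^{2k+1}$. Assume one of the following.*

**(a)** *$\mu=0$ and $p>0$ in $\overline{\Omega(t)}\setminus\Gamma(t)$. The method uses either velocity space, any $\gamma\ge0$, and $M=\infty$.*

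**(b)** *$0\le\mu\le c_\mu h$ for a fixed $c_\mu$. The method uses $V_h=V_h^0$, $\gamma>0$ and $M_0\le M<\infty$, where $M_0$ depends only on $k$, $l$ and the bounds for $u$.*

*Then there are constants $h_0,\lambda_0,C$, with the dependencies stated in Section 1.1, such that the following holds. If $h\le h_0$, $\lambda\ge\lambda_0$ and $\lambda\tau\le1$, then every solution of (3.3)–(3.4) satisfies, for all $t_n\le T$,*

$$
\begin{aligned}
&\int\chi^n|u^n-u(t_n)|^2+\|\chi^n-\chi(t_n)\|_1^2+\int|\chi^n-\chi(t_n)|\operatorname{dist}(x,\Gamma(t_n))\\
&\qquad+\mu\int_0^{t_n}\!\!\int\chi_h|\epsilon(u_h-u)|^2\,dt\ \le\ Ce^{\lambda T}\bigl(h^{k+1/2}+(\lambda\tau)^l\bigr)^2 .
\end{aligned}\tag{3.5}
$$

If the discrete surface is a normal graph of small height $y$ over $\Gamma(t_n)$, the third term is comparable to $\|y\|_{L^2(\Gamma(t_n))}^2$. The theorem does not assume that it is one.

**Remark 3.4.** The weight $\omega$ provides control of the error inside each slab. Like a Nitsche penalty, the parameter $\lambda$ must exceed a threshold, but here the threshold depends on the solution. The choice $\lambda=\log\log(1/h)$ is admissible for small $h$ without this knowledge, and costs only logarithmic factors.

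## 4. Examples

We report no computations. Instead we indicate which flows satisfy the hypotheses.

### 4.1. Gravity Waves

Let $D$ be periodic in the horizontal directions, let the fluid cover the bottom $x_d=0$, and let $\mu=0$ and $f=-ge_d$. For irrotational flow, $-\Delta p=|\nabla u|^2\ge0$ in $\Omega$, $p=0$ on $\Gamma$, and $\partial_np=g>0$ on the bottom. As observed in [30, 31], the maximum principle and Hopf's lemma give $p>0$ and A2. Hence case (a) covers every smooth periodic irrotational gravity wave satisfying A1, including waves that have overturned.

### 4.2. Rotational and Viscous Flows

Vorticity can make the pressure negative inside the fluid. Case (b) with $\mu=0$ covers all inviscid solutions satisfying A1 and A2, irrespective of this sign.

For $\mu>0$, the constants in case (b) depend on derivatives of the solution, as in [6], and boundary layers can make them large. Corollary 7.2 gives a complementary estimate that does not involve any derivative bound for the viscous solution.

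## 5. Useful Inequalities and Interpolation Estimates

In this section we assume the hypotheses of Theorem 3.3, with $h\le h_0$ and $\lambda\tau\le1$. We write

$$
\zeta=h^{k+1/2}+(\lambda\tau)^l .
$$

### 5.1. Extension of the Exact Solution

**Lemma 5.1.** *The functions $u,p$ have smooth extensions to $\overline D\times[0,T]$ with $\nabla\cdot u=0$ in $D$ and $u\cdot n=0$ on $\partial D$. There is a smooth function $\varphi$ with $\Omega(t)=\{\varphi(t)>0\}$ such that*

$$
R=D_tu-\nabla\cdot(2\mu\epsilon(u))+\nabla p-f,\qquad \Sigma=2\mu\epsilon(u)-(p-\varphi)I
$$

*satisfy*

$$
|\varphi|\sim\operatorname{dist}(x,\Gamma(t)),\qquad |D_t\varphi|\lesssim|\varphi|,\qquad |R|\lesssim(1-\chi)|\varphi|,\qquad|\nabla\cdot\Sigma|\lesssim\mu+|\varphi| .\tag{5.1}
$$

*In case (a) one can take $\varphi=p$, so that $\Sigma=0$.*

**Proof.** Extend $u$ smoothly so that it vanishes outside a thin collar of $\overline{\Omega(t)}$. Its divergence vanishes on $\overline{\Omega(t)}$ and near $\partial D$, and has mean zero. Pull the divergence back, as a density, by a smooth isotopy that maps $\Omega(0)$ to $\Omega(t)$ and is the identity near $\partial D$. On the connected Lipschitz set $D\setminus\overline{\Omega(0)}$, the Bogovskii operator is a right inverse of the divergence that maps mean-zero functions in $H_0^s$ boundedly into $H_0^{s+1}$ for every integer $s\ge0$ [32, Section III.3]. Apply it, push the result forward by the Piola transform, and subtract. This gives the extension of $u$.

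Extend $p$ smoothly. By A2 we can choose $\varphi$ positive in $\overline\Omega\setminus\Gamma$ and negative outside $\overline\Omega$, with $\nabla\varphi=(\partial_np)n$ on $\Gamma$. In case (a), we extend $p$ by negative values and take $\varphi=p$.

The first estimate in (5.1) follows. The second holds because $D_t\varphi=0$ on $\Gamma$, and the third because $R=0$ in $\Omega$. On $\Gamma$, the vector $\nabla(p-\varphi)$ is the tangential gradient of $p=2\mu\,n\cdot\epsilon(u)n$. It is therefore $O(\mu)$, which gives the last estimate. ∎

### 5.2. Inequalities for Volume Fractions

At a fixed time, and for a volume fraction $c$, put

$$
B_K(c)=\int_K|c-\chi|\,|\varphi|,\qquad B(c)=B_D(c).
$$

The set $\{|\varphi|\le s\}$ has measure $\lesssim s$, and its intersection with a cell $K$ has measure $\lesssim sh^{d-1}$. Splitting the integral at $|\varphi|=s$ and optimizing in $s$ gives

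$$
\|c-\chi\|_1\lesssim B(c)^{1/2},\qquad\int_K|c-\chi|\lesssim h^{(d-1)/2}B_K(c)^{1/2}.\tag{5.2}
$$

We call a cell $K$ *full* if $\int_Kc\ge\frac12|K|$. On a full cell, every polynomial $v$ of bounded degree satisfies

$$
h^d\|v\|_{L^\infty(K)}^2\lesssim\int_Kc\,|v|^2 .\tag{5.3}
$$

Indeed, on the unit cube the right-hand side is continuous and positive on the product of the weak-$*$ compact set of such $c$ and the unit sphere of polynomials.

### 5.3. Interpolation Operators

We use commuting spline operators in the manner of [33]. In one variable, assign to each B-spline of $\mathcal S^{k+1}$ a cell in its support, by the same rule for all B-splines away from the endpoints. Interpolate a function $g$ at $k+2$ equidistant points of that cell, including its ends, and take the coefficient of the B-spline in the expansion of this polynomial. These coefficients define $\pi^1g\in\mathcal S^{k+1}$.

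The operator $\pi^1$ is local and $L^\infty$-stable, reproduces polynomials of degree $k+1$, and preserves endpoint values. Set $\pi^0g=(\pi^1G)'$, where $G$ is a local primitive of $g$. Then $\pi^0$ maps into $\mathcal S^k$, is local and stable, and reproduces polynomials of degree $k$. Away from the endpoints, both operators commute with shifts by $h$.

Let $\pi_h$ act on the $i$-th component of a field by $\pi^1$ in $x_i$ and by $\pi^0$ in the other variables. Since $(\pi^1g)'=\pi^0g'$, we have $\pi_hu\in V_h^0$. Put $\eta=u-\pi_hu$.

On a patch of diameter $O(h)$, let $\mathsf T$ be a Taylor polynomial of $u$ of total degree $k+1$. Stability and inverse estimates give, cell by cell,

$$
\eta=(\mathsf T-\pi_h\mathsf T)+\rho,\qquad|\partial^\alpha\rho|\lesssim h^{k+2-|\alpha|}\quad\text{for }|\alpha|\le k+2 .\tag{5.4}
$$

Only the monomials $x_j^{k+1}$ can fail to be reproduced. Thus $\mathsf T-\pi_h\mathsf T$ is a sum of univariate, continuous, piecewise polynomial functions of degree at most $k+1$ and size $O(h^{k+1})$. Away from $\partial D$ it is $h$-periodic in each variable, because a shift changes $\mathsf T$ by a polynomial of degree $k$. In particular,

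$$
\|\eta\|_\infty+\|\partial_t\eta\|_\infty+h\|\nabla\eta\|_\infty\lesssim h^{k+1},\tag{5.5}
$$

and the cellwise derivatives of $\pi_hu$ up to order $k+2$ are bounded. The same holds for those of its time derivatives.

**Lemma 5.2.** *There is a pair $\tilde W=(\tilde q,\tilde u)$ that is continuous in time, belongs to $\mathcal W_n$ on each slab, and has $\nabla\cdot\tilde u=0$, such that $\tilde P=P(\tilde W)$ satisfies*

$$
\|\tilde u-\pi_hu\|_{W^{1,\infty}}+\|\tilde P-\varphi\|_{W^{1,\infty}}\lesssim\zeta,\qquad s_h(\tilde W,\tilde W)\lesssim\zeta^2 .\tag{5.6}
$$

*The $W^{1,\infty}$ norms are taken in space and time.*

**Proof.** Let $I_h$ be the nodal interpolant onto $Q_h$, and set

$$
W^\circ=\bigl(I_h(\varphi-\tfrac12|\pi_hu|^2),\ \pi_hu\bigr).
$$

The argument of $I_h$ is continuous. It has bounded cellwise derivatives up to order $k+2$, and so do its time derivatives. Hence $P(W^\circ)-\varphi=O(h^{k+1})$ in $W^{1,\infty}$.

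Moreover, $W^\circ$ differs uniformly by $O(h^{k+1})$ from the smooth pair $(\varphi-\frac12|u|^2,u)$. Subtracting a Taylor polynomial of degree $k$ on the two cells at each face, and using inverse estimates, gives $j(W^\circ,W^\circ)\lesssim h^{2k+2}$.

On $I_n$, let $\tilde W$ interpolate $W^\circ$ at $l+1$ equidistant values of $\vartheta=(e^{\lambda(t-t_{n-1})}-1)/\lambda$, including the ends. The range of $\vartheta$ has length comparable to $\tau$, and $|d^it/d\vartheta^i|\lesssim\lambda^{i-1}$. Therefore $\tilde W-W^\circ=O((\lambda\tau)^l)$ in $W^{1,\infty}$. The Lebesgue constant is independent of $\lambda$ and $\tau$, so the bound for $j$ is inherited. Since $\delta\le h^{2k+1}$, (5.6) follows. ∎

In particular $|\tilde u|$ and $|\nabla\tilde u|$ are bounded independently of $h,\tau,\lambda$. We take such a bound as $M_0$.

The term $(u\cdot\nabla)\eta$ is only $O(h^k)$. The next lemma recovers half an order for an arbitrary volume fraction.

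**Lemma 5.3.** *For every volume fraction $c$ and every $v\in V_h^1$,*

$$
\Bigl|\int c\,v\cdot(u\cdot\nabla)\eta\Bigr|\lesssim h^k\bigl(h+\|c-\chi\|_1\bigr)^{1/2}\|c^{1/2}v\| .
$$

**Proof.** We treat one component and omit its index. Write $g=u\cdot\nabla\eta$, so that $|g|\lesssim h^k$, and expand $v=\sum_\nu v_\nu b_\nu$ in tensor product B-splines.

Call $\nu$ *good* if the support of $b_\nu$ lies in $\Omega$, consists of full cells, and is at distance at least $C_0h$ from $\partial D$. Here $C_0$ is large enough for the periodicity in (5.4) to hold on the support. Let $v_1$ be the part of the expansion with good indices. By local linear independence of B-splines and (5.3),

$$
\|v_1\|^2\lesssim\sum_{\nu\text{ good}}h^d|v_\nu|^2\lesssim\|c^{1/2}v\|^2 .\tag{5.7}
$$

For good $\nu$, the shifts of $b_\nu$ by multiples of $h$ sum to one. Hence $\int b_\nu\,\partial_jw=0$ for every Lipschitz function $w$ that is $h$-periodic in all variables. Freezing $u$ on the support of $b_\nu$ and using (5.4), we obtain $|\int b_\nu g|\lesssim h^{k+1+d}$. Since $\chi=1$ on the support of $v_1$,

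$$
\Bigl|\int c\,v_1g\Bigr|\le\Bigl|\int v_1g\Bigr|+\int|c-\chi||v_1||g|\lesssim\bigl(h^{k+1}+h^k\|c-\chi\|_1^{1/2}\bigr)\|c^{1/2}v\| .
$$

Let $U$ be the union of the remaining supports. If one of them meets $\Omega$, then it lies within $O(h)$ of $\Gamma\cup\partial D$, or it contains a cell of $\Omega$ that is not full. Such cells have total measure at most $2\|c-\chi\|_1$. Thus

$$
\int_Uc\le|U\cap\Omega|+\|c-\chi\|_1\lesssim h+\|c-\chi\|_1 .
$$

By (5.7), $\|c^{1/2}(v-v_1)\|\lesssim\|c^{1/2}v\|$. The Cauchy–Schwarz inequality on $U$ now bounds $\int c\,(v-v_1)g$ as claimed. ∎

### 5.4. The Role of the Ghost Penalties

Case (b) requires control of the velocity error in parts of $\Omega$ that the discrete fluid does not occupy. Near full cells the ghost penalty provides it, as in [4, 6]. Elsewhere we use the limiter and the fact that a missing cell makes $B$ large.

For $u_h\in V_h$ and a volume fraction $c$, put $e=u_h-\tilde u$ and

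$$
\mathcal D=2\mu\int c\,|\epsilon(e)|^2+\frac{\gamma}{2h}j(e,e)+N(u_h;e).\tag{5.8}
$$

If $|b|\le M$, then $(a-a^M)\cdot(a-b)\ge|a-a^M|^2$. With $Y_0=|u_h-u_h^M|$ and $Y_1=|\epsilon(u_h)-\epsilon(u_h)^M|$, we therefore have, for $M\ge M_0$,

$$
N(u_h;e)\ge\|Y_0\|^2+\mu\|Y_1\|^2,\qquad|e|\le2M+Y_0,\qquad|\epsilon(e)|\le2M+Y_1 .\tag{5.9}
$$

**Lemma 5.4.** *In case (b), for every $\theta>0$ there is $C_\theta$ such that*

$$
\int|c-\chi|\bigl(|\varphi||e|+\mu|e|+\mu|\epsilon(e)|\bigr)\le\theta\mathcal D+C_\theta\Bigl(B(c)+\int c|e|^2\Bigr).
$$

**Proof.** By (5.9) and Young's inequality, the first term is at most $C_\theta B(c)+\theta\|Y_0\|^2$.

For the others, put $G=|e|+|\epsilon(e)|$. Call a cell *near* if its distance to $\Gamma$ is less than $h$. To each near cell $K$ assign a cell $K'\subset\Omega$ that is not near and lies within $O(h)$ of $K$. This is possible for $h\le h_0$ because the exact surface is smooth.

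*Cells that are not near, and near cells for which $K'$ is not full.* In the first case $\int_K|c-\chi|\lesssim h^{-1}B_K(c)$. In the second, $\int_K|c-\chi|\le h^d\lesssim h^{-1}B_{K'}(c)$. In both, (5.9) gives

$$
\mu\int_K|c-\chi|\,G\le C_\theta\,\mu\int_K|c-\chi|+\theta\mu\int_K(Y_0^2+Y_1^2).
$$

Since $\mu\le c_\mu h$, the first term on the right is bounded by a multiple of $B_K(c)$ or $B_{K'}(c)$.

*Near cells for which $K'$ is full.* Join $K$ to $K'$ by a chain of boundedly many face neighbours. Let $j_K$ be the part of $j(e,e)$ on the faces of this chain. Taylor expansion across each face shows that the polynomials representing $e$ on $K$ and on $K'$ differ by $O(j_K^{1/2})$ in $L^2(K)$. With inverse estimates and (5.3),

$$
h^d\|G\|_{L^\infty(K)}^2\lesssim\int_{K'}c\,G^2+h^{-2}j_K .
$$

Together with (5.2), this gives

$$
\mu\int_K|c-\chi|\,G\le C_\theta\frac\mu h B_K(c)+\theta\mu\Bigl(\int_{K'}c\,G^2+h^{-2}j_K\Bigr).
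$$

Each cell and each face is used a bounded number of times. Sum over all cells, use $\mu h^{-2}\le c_\mu h^{-1}$ and $\gamma>0$, and rescale $\theta$. ∎

## 6. Stability Properties

For a volume fraction $c$, a velocity $u$ and a pair $Z=(\psi,v)$, define

$$
\mathcal P(Z)=\int\Psi(P(Z)),\qquad
E(c,u\,|\,Z)=\int\Bigl(\frac c2|u-v|^2+\Psi(P(Z))-cP(Z)+\frac\kappa2c^2\Bigr).
$$

By (3.1), the relative energy $E$ is nonnegative. It vanishes if $u=v$ and $c\in H(P(Z))$. Expanding the square gives

$$
m(c,u;Z)=\mathcal E(c,u)+\mathcal P(Z)-E(c,u\,|\,Z).\tag{6.1}
$$

If $P$ is Lipschitz and $c\in H(P)$, then $\partial\Psi(P)=c\,\partial P$ almost everywhere, for every space or time derivative $\partial$. This remains true for $\kappa=0$, because $\partial P=0$ almost everywhere on $\{P=0\}$.

The next lemma is the basis of both theorems.

**Lemma 6.1.** *Let $W_h\in\mathcal W_n$, $\chi_h$, $\chi^n$ and $u^n$ satisfy (3.3). Let $\tilde W=(\tilde q,\tilde u)\in\mathcal W_n$ be any pair with $\nabla\cdot\tilde u=0$. Put $\tilde P=P(\tilde W)$, choose $\tilde\chi\in H(\tilde P)$, and set*

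$$
e=u_h-\tilde u,\qquad\tilde D_t=\partial_t+\tilde u\cdot\nabla,\qquad E=E(\chi_h,u_h\,|\,\tilde W),\qquad E^i=E(\chi^i,u^i\,|\,\tilde W(t_i)).
$$

*Then*

$$
A_n\bigl(\omega(W_h-\tilde W)\bigr)\ge\omega(t_n)E^n-\omega(t_{n-1})E^{n-1}+\int_{I_n}\omega\,(\lambda E-\mathcal R)\,dt,\tag{6.2}
$$

*where*

$$
\mathcal R=\int(\tilde\chi-\chi_h)\,\tilde D_t\tilde P-\int\chi_h\,e\cdot\bigl(\tilde D_t\tilde u+\nabla\tilde P-f+(e\cdot\nabla)\tilde u\bigr).\tag{6.3}
$$

**Proof.** Put $P_h=P(W_h)$ and $\mathcal G=\mathcal P(W_h)-\mathcal P(\tilde W)$. By (6.1) and (3.3),

$$
\begin{aligned}
m(\chi_h,u_h;W_h-\tilde W)&=\mathcal G+E,\\
m\bigl(\chi^n,u^n;(W_h-\tilde W)(t_n^-)\bigr)&=\mathcal G(t_n^-)+E^n,\\
m\bigl(\chi^{n-1},u^{n-1};(W_h-\tilde W)(t_{n-1}^+)\bigr)&\le\mathcal G(t_{n-1}^+)+E^{n-1}.
\end{aligned}
$$

In the last line we dropped the nonnegative quantity $E(\chi^{n-1},u^{n-1}\,|\,W_h(t_{n-1}^+))$. The chain rule and $u_h\cdot n=0$ give

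$$
m(\chi_h,u_h;\partial_tW_h)=\int\chi_h\,\partial_tP_h=\frac d{dt}\mathcal P(W_h),
$$

$$
F(\chi_h,W_h;W_h)=\int\nabla\cdot(\Psi(P_h)u_h)+\int\chi_hf\cdot u_h=\int\chi_hf\cdot u_h .
$$

Insert these relations into $A_n$. The terms containing $\mathcal G$ form the integral of $(\omega\mathcal G)'$ and its endpoint values, so they cancel. Since $\omega'=-\lambda\omega$, we obtain (6.2) with

$$
\mathcal R=\frac d{dt}\mathcal P(\tilde W)+\int\chi_hf\cdot u_h-m(\chi_h,u_h;\partial_t\tilde W)-F(\chi_h,W_h;\tilde W).\tag{6.4}
$$

It remains to identify this expression. Since $\tilde u$ is solenoidal and tangential to $\partial D$, we have $\int\tilde u\cdot\nabla\Psi(\tilde P)=0$. Hence

$$
\frac d{dt}\mathcal P(\tilde W)=\int\tilde\chi\,\tilde D_t\tilde P .
$$

The term $\int\Psi(P_h)\nabla\cdot\tilde u$ in $F$ vanishes, which removes the discrete pressure. Let $D_h=\tilde D_t+e\cdot\nabla$. Using $\tilde q=\tilde P-\frac12|\tilde u|^2$, we find

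$$
\begin{aligned}
m(\chi_h,u_h;\partial_t\tilde W)+F(\chi_h,W_h;\tilde W)
&=\int\chi_h\bigl(D_h\tilde q+u_h\cdot D_h\tilde u+f\cdot\tilde u\bigr)\\
&=\int\chi_h\bigl(D_h\tilde P+e\cdot D_h\tilde u+f\cdot\tilde u\bigr).
\end{aligned}
$$

Substitution into (6.4) gives (6.3). ∎

**Proof of Theorem 3.2.** Take $\tilde W=0$ in Lemma 6.1. Then $E=\mathcal E(\chi_h,u_h)$ and

$$
\mathcal R=\int\chi_hf\cdot u_h\le E+\tfrac12\|f\|^2 .
$$

Write $\mathcal E^n=\mathcal E(\chi^n,u^n)$. Since $\lambda\ge1$ and $N(u_h;u_h)\ge0$, every $W_h\in\mathcal W_n$ with (3.3) satisfies

$$
(A_n+S_n)(\omega W_h)\ge\omega(t_n)\mathcal E^n-\omega(t_{n-1})\mathcal E^{n-1}+\int_{I_n}\omega\bigl(\delta\|W_h\|^2-\tfrac12\|f\|^2\bigr)dt .\tag{6.5}
$$

For $\kappa>0$, the left-hand side of (3.4) depends continuously on $W_h$, and (6.5) is positive on a large sphere of $\mathcal W_n$. Brouwer's theorem gives a solution.

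For $\kappa=0$, take solutions with $\kappa\downarrow0$ and the same data at $t_{n-1}$. They are bounded by (6.5). Along a subsequence, $W_h$ converges in the finite-dimensional space $\mathcal W_n$, and $\chi_h$ and $\chi^n$ converge weakly-$*$. Since $P(W_h)$ converges uniformly, the limits satisfy (3.3). Equation (3.4) is affine in the volume fractions, so it passes to the limit.

For any solution, summing (6.5) over the slabs gives

$$
\omega(t_n)\mathcal E^n+\delta\int_0^{t_n}\omega\|W_h\|^2dt\le\mathcal E_* .
$$

This proves the energy bound. Testing (3.4) with $Z=(e^{\lambda t},0)$ gives

$$
\int\chi^n-\int\chi^{n-1}=-\delta\int_{I_n}\int q_h\,dt .
$$

The mass bound follows by summation and the Cauchy–Schwarz inequality. ∎

## 7. A Priori Error Estimates

From now on $\tilde W$ is the pair of Lemma 5.2. We first relate the relative energy to the errors in (3.5), then bound the remainder (6.3), and finally sum over the slabs.

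### 7.1. Interpolation Error Estimates

For every volume fraction $c$ and every velocity $w$, we claim that

$$
\int c|w-\tilde u|^2+B(c)\lesssim E(c,w\,|\,\tilde W)+\zeta^2,\qquad E(\chi,u\,|\,\tilde W)\lesssim\zeta^2 .\tag{7.1}
$$

To see this, choose $z\sim\zeta$ with $\kappa\le z$ and $\|\tilde P-\varphi\|_\infty\le z$. Consider the nonnegative integrand

$$
r=\Psi(\tilde P)-c\tilde P+\tfrac\kappa2c^2 .
$$

Where $\varphi\ge4z$, we have $r=(1-c)\bigl(\tilde P-\frac\kappa2(1+c)\bigr)\ge\frac12(1-c)\varphi$. Where $\varphi\le-4z$, we have $r\ge c|\tilde P|\ge\frac12c|\varphi|$. In both regions $r=0$ if $c=\chi$. The remaining strip has measure $\lesssim\zeta$, and on it $r+|\varphi|\lesssim\zeta$. With (5.5) and (5.6), this proves (7.1).

Taking $c=\tilde\chi$ and $w=\tilde u$ shows also that $B(\tilde\chi)\lesssim\zeta^2$.

### 7.2. Consistency Error Estimates

**Lemma 7.1.** *Let $\mathcal D$ be given by (5.8) with $c=\chi_h$. There is a constant $C_1$, independent of $\lambda$, such that for almost every $t$,*

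$$
\mathcal R-2\mu\int\chi_h\,\epsilon(\tilde u):\epsilon(e)\le C_1(E+\zeta^2)+\tfrac12\mathcal D .
$$

**Proof.** Write $B=B(\chi_h)$. By (7.1), $\int\chi_h|e|^2+B\lesssim E+\zeta^2$. By (5.1), (5.5) and (5.6),

$$
|\tilde D_t\tilde P|\lesssim|\varphi|+\zeta,\qquad
\tilde D_t\tilde u+\nabla\tilde P-f=R+\nabla\cdot\Sigma-(u\cdot\nabla)\eta+O(\zeta).
$$

We estimate the resulting terms in turn.

**Term I: the motion of the surface.** Insert $\chi$ between $\tilde\chi$ and $\chi_h$ and use (5.2). This gives

$$
\Bigl|\int(\tilde\chi-\chi_h)\tilde D_t\tilde P\Bigr|\lesssim B+B(\tilde\chi)+\zeta\bigl(B^{1/2}+B(\tilde\chi)^{1/2}\bigr)\lesssim E+\zeta^2 .
$$

**Term II: the nonlinearity and the extension.** Since $\nabla\tilde u$ is bounded and $\chi_h|R|^2\lesssim|\chi_h-\chi||\varphi|$,

$$
\int\chi_h|e|\bigl(|e||\nabla\tilde u|+|R|+\zeta\bigr)\lesssim E+B+\zeta^2\lesssim E+\zeta^2 .
$$

**Term III: the convective interpolation error.** By Lemma 5.3 and (5.2),

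$$
\Bigl|\int\chi_he\cdot(u\cdot\nabla)\eta\Bigr|\lesssim E+h^{2k+1}+h^{2k}B^{1/2}\lesssim E+B+h^{2k+1}+h^{4k}.
$$

This is $\lesssim E+\zeta^2$ because $k\ge1$.

**Term IV: the stress.** In case (a), $\mu=0$ and $\Sigma=0$, so the proof is complete. In case (b), $\mu\|\nabla(\tilde u-u)\|^2\lesssim\zeta^2$ because $\mu\le c_\mu h$. Replacing $\epsilon(\tilde u)$ by $\epsilon(u)$ therefore costs at most $C\zeta^2+\frac14\mathcal D$.

Since $\nabla\cdot e=0$, the remaining terms are

$$
-\int\chi_h\bigl(e\cdot(\nabla\cdot\Sigma)+2\mu\epsilon(u):\epsilon(e)\bigr)=-\int\chi_h\,\nabla\cdot(\Sigma e).
$$

We have $\Sigma n=0$ on $\Gamma$ by (2.2), and $\Sigma n\cdot e=0$ on the wetted walls. Hence $\int\chi\,\nabla\cdot(\Sigma e)=0$, and we may replace $\chi_h$ by $\chi_h-\chi$. By (5.1),

$$
|\nabla\cdot(\Sigma e)|\lesssim|\varphi||e|+\mu|e|+\mu|\epsilon(e)| .
$$

Lemma 5.4, with $\theta$ small, bounds the integral by $\frac14\mathcal D+C(E+\zeta^2)$. ∎

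### 7.3. A Priori Error Estimates

**Proof of Theorem 3.3.** Test (3.4) with $Z=W_h-\tilde W$. Since $s_h$ is symmetric and nonnegative,

$$
s_h(W_h,W_h-\tilde W)\ge\frac\gamma{2h}j(e,e)-\frac12s_h(\tilde W,\tilde W).
$$

Lemmas 6.1 and 7.1, together with (5.6), give

$$
\omega(t_n)E^n+\int_{I_n}\omega\Bigl((\lambda-C_1)E+\frac12\mathcal D\Bigr)dt\le\omega(t_{n-1})E^{n-1}+C\zeta^2\int_{I_n}\omega\,dt .
$$

Set $\lambda_0=\max(1,C_1)$. The pair $\tilde W$ is continuous in time, so these inequalities telescope. By (7.1), $E^0\lesssim\zeta^2$. Therefore

$$
E^n+\int_0^{t_n}\mathcal D\,dt\lesssim e^{\lambda T}\zeta^2 .
$$

Now (7.1), (5.1) and (5.2) bound the second and third terms of (3.5). The first and fourth follow after replacing $\tilde u$ by $u$, using (5.5) and (5.6). ∎

The same computation applies to viscous solutions of low regularity. Call $(\chi^\mu,u^\mu)$ a *finite-energy solution* if $\chi^\mu$ is a volume fraction, the time-integrated form of (3.2) holds for all smooth $Z$ with $v$ solenoidal and tangential to $\partial D$, and, with $\kappa=0$,

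$$
\mathcal E(\chi^\mu,u^\mu)(t)+2\mu\int_0^t\!\!\int\chi^\mu|\epsilon(u^\mu)|^2\le\mathcal E(\chi^\mu,u^\mu)(0)+\int_0^t\!\!\int\chi^\mu f\cdot u^\mu\quad\text{for all }t .
$$

Every classical solution of (2.1)–(2.2) has these properties.

**Corollary 7.2.** *Let $(\Omega,u,p)$ be an inviscid solution as in Theorem 3.3(a). Let $(\chi^\mu,u^\mu)$ be a finite-energy solution with the same data and any viscosity $\mu\ge0$. Run the method with viscosity $\mu$ and the other parameters as in case (a). Then*

$$
\|\chi^n-\chi^\mu(t_n)\|_1+\|\chi^nu^n-(\chi^\mu u^\mu)(t_n)\|_1\le Ce^{\lambda T/2}\bigl(h^{k+1/2}+(\lambda\tau)^l+\mu^{1/2}\bigr),
$$

*where $C$, $h_0$ and $\lambda_0$ are independent of $\mu$ and of the viscous solution.*

**Proof.** We compare both solutions with the inviscid one. For the discrete solution, the only new term in the preceding proof is

$$
2\mu\int\chi_h\,\epsilon(u_h):\epsilon(e)\ge-\frac\mu2\|\epsilon(\tilde u)\|^2 .
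$$

Hence $E^n\lesssim e^{\lambda T}(\zeta^2+\mu)$.

For the viscous solution take $\kappa=0$ and $W=(p-\frac12|u|^2,u)$, and put $E^\mu=E(\chi^\mu,u^\mu\,|\,W)$. Subtract (3.2), tested with $W$, from the energy inequality. By (6.1) and the computation following (6.4),

$$
E^\mu(t)\le\int_0^t\Bigl(\mathcal R+\frac\mu2\|\epsilon(u)\|^2\Bigr)ds .
$$

Here $\mathcal R$ is (6.3), with $(\chi^\mu,u^\mu)$ and $W$ in place of the discrete and comparison functions. Terms I and II, with $\zeta=0$, give $\mathcal R\lesssim E^\mu$. Gronwall's inequality yields $E^\mu\lesssim\mu$.

Finally, $\|cw-\chi u\|_1\le\|c^{1/2}(w-u)\|+\|u\|_\infty\|c-\chi\|_1$. The claim follows from (5.2), (7.1) and the triangle inequality. ∎

**Remark 7.3.** Section 6 uses only that the spaces are finite-dimensional and Lipschitz, that velocities are tangential to $\partial D$, and that $Q_h$ contains the constants. On any mesh, the proof of case (a) gives an error $O(\zeta)$ whenever the trial spaces contain a time-continuous pair $\tilde W$ with solenoidal velocity that is within $O(\zeta)$ of $(p-\frac12|u|^2,u)$ in $W^{1,\infty}$, provided $\kappa^2+s_h(\tilde W,\tilde W)\lesssim\zeta^2$. The Cartesian structure serves there only to construct such a pair and to gain the last half order.

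## 8. Conclusions

We have analyzed a fixed-mesh method of arbitrary order for incompressible flow with an unknown free surface. The method remains solvable and stable through changes of topology. While the exact solution is smooth, it converges with order $h^{k+1/2}+\tau^l$, both for the Euler equations and for the Navier–Stokes equations with $\mu\lesssim h$. The proof needs no regularity of the discrete surface, because the relative energy measures the surface error as a weighted volume and the discrete pressure drops out of its balance.

The analysis has limits. It assumes exact integration and an exact solution of the nonlinear equations, whose uniqueness we do not claim. It gives no error estimate for the pressure and no rate after the exact surface has become singular. Surface tension, unfitted solid walls and a high-order estimate for $\mu\gg h$ are not covered.
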